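\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry,mathrsfs}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\p}{\mathfrak p}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CE}{\mathcal E}
\newcommand{\CJ}{\mathcal J}
\newcommand{\CL}{\mathcal L}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Kos}{\mathrm{Kos}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\bb}{\mathbf b}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}

\begin{document}

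\title[$p$-adic $L$-functions at arbitrary slope]{$p$-adic $L$-functions for Rankin-Selberg convolutions at arbitrary slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For cuspidal representations of $\GL(n+1)\times\GL(n)$ of compatible weights over any number field, we attach a $p$-adic $L$-function to every half-dimensional subrepresentation of the Weil-Deligne representation at $p$. It has the expected Euler factors, and its growth is bounded by the distance between the Newton and Hodge polygons. The slope is not restricted and no $U_p$-eigenvector is needed. We also prove Kummer congruences for the critical values with no hypothesis at $p$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A motive with critical values is expected to have many $p$-adic $L$-functions. Coates and Perrin-Riou \cite{CPR} predict a bounded measure at an ordinary prime. At a general good prime, Panchishkin \cite{Pan} predicts a distribution attached to the $d^+$ Frobenius eigenvalues of smallest valuation, with growth governed by the distance between the Newton and Hodge polygons. In Perrin-Riou's theory \cite{PR} there is one for \emph{every} choice of $d^+$ eigenvalues.

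For $\GL(n+1)\times\GL(n)$, the constructions by modular symbols start from a $U_p$-eigenvector. This is the case in Januszewski's theorem \cite{Jan16}, which is our point of departure. An eigenvector orders the Hecke roots $\alpha_i$, $\beta_l$ of the two factors and selects the products $\alpha_i\beta_l$ with $i+l\le n+1$. For $n\ge2$ there are choices of eigenvalues not of this shape, and Panchishkin's may be one of them. At a bad prime there may be no eigenvector with non-zero eigenvalue. In this article we treat all choices, at all primes.

Let $k$ be a number field, and let $\pi$ and $\sigma$ be regular algebraic cuspidal automorphic representations of $\GL_{n+1}(\A_k)$ and $\GL_n(\A_k)$ with compatible weights. Put $\Pi=\pi\otimes\sigma$ and $d=n(n+1)/2$, and write $\Lambda$ for the completed Rankin-Selberg $L$-function. Let $C(p^\infty)$ be the Galois group of the maximal abelian extension of $k$ unramified outside $p\infty$.

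We twist by \emph{balanced} algebraic Hecke characters $\chi$ unramified outside $p\infty$ (section \ref{sec:modules}). In the setting of \cite{Jan16} they include all $\chi_0|\cdot|^l$ with $\chi_0$ of finite order and $\frac12+l$ critical. Such a $\chi$ has an infinity type $j=(j_\iota)$, a sign $\sgn\chi$, and a $p$-adic avatar $\widehat\chi$ on $C(p^\infty)$. We set
\begin{equation}\label{eq:lalg}
L^{\rm alg}(\chi):=\sqrt{-1}^{\,d\sum_\iota j_\iota}\cdot\frac{\Lambda(\frac12,\Pi\otimes\chi)}{\Omega^{\sgn\chi}},
\end{equation}
with cohomological periods $\Omega^{\varepsilon}\in\C^\times$ that depend neither on $j$ nor on $p$.

For $\p\mid p$, let $\rho(\pi_\p)\otimes\rho(\sigma_\p)$ be the Weil-Deligne representation of the pair. It has dimension $2d$. Let $w(\p)$ be the height of its Hodge polygon at $d$, as in \eqref{eq:hodge}. The \emph{slope} of a $d$-dimensional Weil-Deligne representation $D$ is
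\begin{equation}\label{eq:slope}
h(D):=\ord\det(\Fr_\p\mid D)-w(\p).
\end{equation}

\begin{introtheorem}\label{thm:A}
Let $p$ be any prime. For each $\p\mid p$ let $D_\p$ be any $d$-dimensional subrepresentation of $\rho(\pi_\p)\otimes\rho(\sigma_\p)$. Then there is a locally analytic distribution $\mu_D$ on $C(p^\infty)$, of growth $(h(D_\p))_{\p\mid p}$, such that for all balanced $\chi$,
$$
\int_{C(p^\infty)}\widehat\chi\,d\mu_D=
\prod_{\p\mid p}\left.\frac{1}{\gamma(s,D_\p\otimes\chi_\p,\psi_\p)\,L(s,\Pi_\p\otimes\chi_\p)}\right|_{s=\frac12}\cdot L^{\rm alg}(\chi).
$$
\end{introtheorem}

For $k=\Q$ and good $p$, this gives the growth and the interpolation of critical values predicted in \cite{Pan,PR}, with cohomological periods in place of Deligne's. If the Frobenius eigenvalues are distinct, there are $\binom{2d}{d}$ choices of $D_\p$, of which $(n+1)!\,n!$ come from eigenvectors. For $n=3$ these numbers are $924$ and $144$.

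Here are two examples with $n=2$ and $k=\Q$. First, let $\pi$ be the symmetric square of a non-CM elliptic curve supersingular at $p$, and let $\sigma$ come from a curve ordinary at $p$. Every $U_p$-eigenvector has slope at least $2$. Theorem \ref{thm:A}, applied to $\rho(\pi_p)$ tensored with the unit root line of $\sigma$, gives a distribution of growth $1$. Second, if $\pi_p$ is supercuspidal and $\sigma_p$ is not, then $U_p$ is nilpotent, but the theorem still applies.

There need not be any $d$-dimensional subrepresentation. The congruences behind Theorem \ref{thm:A} hold even then. Put $\varepsilon_p(\chi)=\prod_{\p\mid p}\varepsilon(\frac12,\chi_\p,\psi_\p)$.

\begin{introtheorem}\label{thm:B}
Let $p$ be any prime, with no condition on $\pi_p$ or $\sigma_p$. There is a constant $C$ such that, for every ideal $\mathfrak f=\prod_{\p\mid p}\p^{c_\p}$ and every finite family of numbers $b_\chi\in\overline\Q_p$ indexed by balanced characters of conductor $\mathfrak f$,
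$$
\Bigl|\sum_\chi b_\chi\,\varepsilon_p(\chi)^{-d}L^{\rm alg}(\chi)\Bigr|_p\le
C\,p^{-\sum_\p c_\p w(\p)}\sup_{x\in C(p^\infty)}\Bigl|\sum_\chi b_\chi\widehat\chi(x)\Bigr|_p .
$$
\end{introtheorem}

The exponents $w(\p)$ cannot be improved in general (section \ref{sec:main}).

We point out what is not proved. For $k=\Q$, growth and interpolation determine $\mu_D$ exactly when $h(D_p)$ is less than the number of critical points. Beyond that range we prove existence, but we do not single out a canonical $\mu_D$, and we say nothing about non-critical values. Compatibility of the weights is assumed throughout, as in \cite{Jan16}.

We recall the earlier work. The modular symbol goes back to Schmidt \cite{Sch} and Kazhdan, Mazur and Schmidt \cite{KMS}, and the non-vanishing of its periods is due to Sun \cite{Sun}. Januszewski \cite{Jan11,Jan16} worked over number fields, assumed finite slope, and obtained a separate distribution for each critical point. In \cite{Jan24} he merged these into one measure in the nearly ordinary case. He also remarked there that this extends, on the cyclotomic line, to slopes bounded by the number of critical points. The most complete result known to us is that of Liu and Sun \cite{LS}. They treat nearly ordinary representations, with the exact factors at $p$ and $\infty$; this is the case $h(D_\p)=0$ of Theorem \ref{thm:A}. Integrality of the critical values is studied in \cite{HMN}.

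Related finite slope constructions exist for $\GL(2)$ \cite{AV,Vis,BW,Bel}, for $\GL(2n)$ \cite{BDW}, for definite unitary groups \cite{Dim} and for $\GL(3)$ \cite{DR}. For modular forms of infinite slope, Rodrigues Jacinto \cite{RJ} obtained from Kato's Euler system a $p$-adic $L$-function on an open part of weight space.

Our proof rests on a dichotomy. There is a number $r_\p$, equal to the number of critical points when $k=\Q$, with two properties. If $h(D_\p)<r_\p$, then $D_\p$ necessarily comes from a $U_\p$-eigenvector. If $h(D_\p)\ge r_\p$, then no distribution relation is needed: the contributions of the individual conductors can be added up without spoiling the growth.

Several tools are borrowed. The Euler factors at $p$ come from Li, Liu, Su and Sun \cite{LLSS}, and those at infinity from \cite{LLS,JLS}; they are used in the same way in \cite{LS}. We interpolate branching vectors on an open orbit as in \cite{BDW,Dim,LS}. Lemma \ref{lem:birch} is a form of the local Birch lemma of \cite{KMS,Jan11,Jan24}, proved by the method of Howe vectors familiar from the stability of $\gamma$-factors (cf.\ \cite{JS}).

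Sections \ref{sec:notation} and \ref{sec:modules} fix notation, weights and periods. Section \ref{sec:main} states the main theorem and deduces Theorems \ref{thm:A} and \ref{thm:B}. Sections \ref{sec:top} and \ref{sec:dist} contain the global construction. Section \ref{sec:padicl} computes the local integrals and proves the main theorem. Section \ref{sec:slope} proves the dichotomy.

\section{Notation}\label{sec:notation}

Fix an isomorphism $\C\cong\overline\Q_p$. Let $\ord$ be the valuation with $\ord p=1$, and $|x|_p=p^{-\ord x}$. The letter $E$ denotes a finite extension of $\Q_p$, enlarged when necessary. The set $\Sigma$ of embeddings $\iota:k\to\C$ is the disjoint union of subsets $\Sigma_\p$, $\p\mid p$. We write $\varpi_\p$, $e_\p$, $q_\p$ for a uniformizer, the ramification index and the residue cardinality, so that $\ord q_\p=\#\Sigma_\p/e_\p$. Put $k_\infty=k\otimes\R$, $k_p=\prod_{\p\mid p}k_\p$ and $\OO_p=\prod_{\p\mid p}\OO_\p$. For $j\in\Z^\Sigma$ and $x$ in $k_\infty^\times$ or $k_p^\times$ put $x^j=\prod_\iota\iota(x)^{j_\iota}$. We view $C(p^\infty)$ as a quotient of $\A_k^\times$. In local arguments we drop the index $\p$.

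Let $\psi$ be the character of $k\backslash\A_k$ with $\psi_\infty(x)=e^{2\pi\sqrt{-1}\tr x}$. Local factors are formed with self-dual measures. We use the unitarily normalized local Langlands correspondence $\rho$, with Frobenius semisimple representations. The geometric Frobenius $\Fr_\p$ is chosen to correspond to $\varpi_\p$.

Let $G=\GL_{n+1}\times\GL_n$, and embed $H=\GL_n$ by $g\mapsto(\diag(g,1),g)$. Let $B=TN$ and $\overline B$ be the upper and lower triangular Borel subgroups of $G$, and $\delta$ the modulus character of $B$. We extend $\psi$ to a character of $N$, using the sum of the superdiagonal entries in the first factor minus that in the second. Put
$$
t(x)=\diag(x^n,\dots,x)\in H,\qquad t=t_\p=t(\varpi_\p).
$$
We write $G(\p^a)$, $H(\p^a)$, etc.\ for principal congruence subgroups.

Let $z_1\in\GL_{n+1}(\Z)$ be the matrix whose $i$-th column lists the coefficients of $(X-1)^{i-1}$ in the basis $1,X,\dots,X^n$. Put $z=(z_1,1)\in N(\Z)$. Let $\tau_1$ be the matrix of multiplication by $X$ on $\Z[X]/(X^{n+1})$ in the basis $\mathbf e_i=(X-1)^{i-1}$. Thus
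\begin{equation}\label{eq:tau}
\tau_1\mathbf e_i=\mathbf e_i+\mathbf e_{i+1}\qquad(i\le n).
\end{equation}
Let $\tau_2$ be the $n\times n$ matrix with entries $-1$ on the subdiagonal and $0$ elsewhere. Put $\tau(Y_1,Y_2)=\tr(\tau_1Y_1)+\tr(\tau_2Y_2)$.

\begin{lem}\label{lem:z}
The map $\overline B\times H\to G$, $(b,y)\mapsto bzy$, is an open immersion over $\Z$. The linear form $\tau$ vanishes on the Lie algebra of $z^{-1}\overline Bz$ and restricts to the trace on that of $H$.
\end{lem}

\begin{proof}
Let $y$ be a point of $H\cap z^{-1}\overline Bz$ over any ring. It acts on polynomials of degree $\le n$, fixes $(X-1)^n$ and preserves divisibility by each $X^i$. On polynomials of degree $<n$ it also preserves divisibility by each $(X-1)^i$. So it multiplies each element of the basis $X^i(X-1)^{n-1-i}$, $0\le i<n$, by a scalar. It also preserves the line spanned by
$$
X^n=(X-1)^n+\sum_{i=0}^{n-1}X^i(X-1)^{n-1-i}.
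$$
Hence $y=1$. The map is therefore a monomorphism between smooth schemes of the same relative dimension, so it is an open immersion. The last two claims hold because $z_1\tau_1z_1^{-1}$ and $\tau_2$ are strictly lower triangular, and by \eqref{eq:tau}.
\end{proof}

In particular, for every $a\ge1$ there is a unique factorization
\begin{equation}\label{eq:factor}
G(\p^a)=\overline B(\p^a)\cdot zH(\p^a)z^{-1}.
\end{equation}
Given a level $a\ge1$, put for $m\ge0$
\begin{gather*}
J=G(\p^a),\qquad N_m=t^mN(\p^a)t^{-m},\qquad J_m=J\cap t^mJt^{-m}=\overline B(\p^a)N_m,\\
K_m=\{y\in H(\p^a)\mid zyz^{-1}\in J_m\}.
\end{gather*}
Since $N_m\subseteq G(\p^{a+m})$, Lemma \ref{lem:z} and \eqref{eq:factor} give
\begin{equation}\label{eq:Km}
K_m=\{y\in H(k_\p)\mid zyz^{-1}\in\overline B(k_\p)J_m\}\subseteq H(\p^{a+m}).
\end{equation}
They also show that conjugation by $z$ identifies $K_0/K_m$ with $J/J_m=N_0/N_m$, a set with $\delta(t)^{-m}$ elements. For tuples $a=(a_\p)$ and $m=(m_\p)$ the same symbols denote the products over $\p\mid p$.

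We identify the local components of $\Pi$ with their $\psi$-Whittaker models. For a local Whittaker function $W$ and a quasi-character $\chi$ put
$$
Z(s,\chi,W)=\int_{(N\cap H)\backslash H}W(g)\chi(\det g)|\det g|^{s-\frac12}dg .
$$
At a finite place $\mathfrak q$ with residue cardinality $q$, we have by \cite[Theorem 2.7]{JPSS}
\begin{equation}\label{eq:jpss}
\{Z(s,\chi,W)\mid W\in\Pi_{\mathfrak q}\}=\C[q^{\pm s}]\cdot L(s,\Pi_{\mathfrak q}\otimes\chi).
\end{equation}
For each finite $\mathfrak q\nmid p$ we fix a vector with $Z(s,1,W)=L(s,\Pi_{\mathfrak q})$, almost always the spherical one. Their product is denoted $v^{(p)}$, and $K^{(p)}$ is a neat compact open subgroup fixing it.

\section{Arithmetic modules and periods}\label{sec:modules}

Let $V$ be the irreducible algebraic representation of $\mathrm{res}_{k/\Q}G$ such that $\Pi_\infty\otimes V^\vee$ has non-zero cohomology. Write $\lambda=(\lambda_\iota,\lambda'_\iota)_{\iota\in\Sigma}$ for its highest weight. We realize $V$ as the space of polynomial functions $P$ with $P(bg)=\lambda(b)P(g)$ for $b\in\overline B$, under right translation. By the branching law, $\det^j$ occurs in $V|_H$ exactly when $j$ lies in the box
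$$
\CJ=\prod_\iota[j_\iota^-,j_\iota^+]\subseteq\Z^\Sigma,
$$
where
$$
j_\iota^-=\max_{1\le i\le n}(\lambda_{\iota,i+1}+\lambda'_{\iota,n+1-i}),\qquad
j_\iota^+=\min_{1\le i\le n}(\lambda_{\iota,i}+\lambda'_{\iota,n+1-i}).
$$
The weights are \emph{compatible} if $\CJ\neq\emptyset$, which we assume. For $j\in\CJ$ let $P_j\in V$ be the vector with $P_j(zy)=\det(y)^j$ for $y\in H$. Put
$$
r_\iota=j_\iota^+-j_\iota^-+1,\qquad r_\p=\frac1{e_\p}\sum_{\iota\in\Sigma_\p}r_\iota .
$$

The Hodge numbers at $\p$ are the increasing sequences
$$
w_i=-\frac1{e_\p}\sum_{\iota\in\Sigma_\p}\Bigl(\lambda_{\iota,i}+\frac{n+2-2i}2\Bigr),\qquad
w'_l=-\frac1{e_\p}\sum_{\iota\in\Sigma_\p}\Bigl(\lambda'_{\iota,l}+\frac{n+1-2l}2\Bigr),
$$
for $1\le i\le n+1$ and $1\le l\le n$. We set
\begin{equation}\label{eq:hodge}
w(\p)=\sum_{i+l\le n+1}(w_i+w'_l)=-\ord\bigl(\lambda(t_\p)\delta(t_\p)^{-1/2}\bigr).
\end{equation}
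If $i+l=n+1$, then $w_i+w_l'\le-\frac1{e}\sum(j_\iota^++\frac12)$. If $i+l=n+2$, then $w_i+w'_l\ge-\frac1e\sum(j_\iota^--\frac12)$. By monotonicity,
\begin{equation}\label{eq:gap}
(w_{i'}+w'_{l'})-(w_i+w'_l)\ge r_\p\qquad\text{whenever } i+l\le n+1<i'+l'.
\end{equation}
In particular $w_{i+1}-w_i\ge r_\p$.

A Hecke character $\chi$ unramified outside $p\infty$ is \emph{balanced} of type $j\in\CJ$ if $\chi_\infty(x)=x^{-j}\cdot\sgn\chi(x)$ for a character $\sgn\chi$ of $\pi_0(k_\infty^\times)$. Its avatar is $\widehat\chi(x)=\chi(x)x_\infty^jx_p^{-j}$. For such $\chi$, the critical points of $L(s,\Pi\otimes\chi)$ are the $\frac12+l$ with $\chi|\cdot|^l$ balanced \cite{KS,Rag}.

Let $K_\infty\subseteq G(k_\infty)$ be the product of the central subgroup $\R_{>0}\times\R_{>0}$ and the identity component of the standard maximal compact subgroup. The lowest degree in which $H^\bullet(\mathfrak g,K_\infty;\Pi_\infty\otimes V^\vee)$ is non-zero is $q_0=\dim H(k_\infty)/(H\cap K_\infty)$. In that degree it is the regular representation of $\pi_0(k_\infty^\times)$ (see \cite[section 8]{Jan16}). Fix a cocycle $\omega$ of degree $q_0$ whose class has non-zero component in each eigenline. Evaluating $\omega$ on a fixed generator of $\bigwedge^{q_0}(\mathfrak h/\mathfrak h\cap\mathfrak k_\infty)$ and pairing with $P_j$ gives a vector $W_j\in\Pi_\infty$.

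The results we quote use another representative $z'\in G(\Z)$ of the open orbit. It lies in the open orbit in every characteristic \cite[Lemma 1.1]{LLSS}. So $z'=bzy_0$ with $b\in\overline B(\Z)$ and $y_0\in H(\Z)$, by Lemma \ref{lem:z}. Put
$$
\xi_0=(-1)^{\#\{(i,l)\,\mid\,1\le l<i,\ i+l\le n+1\}},\qquad \xi=\xi_0\det y_0\in\{\pm1\}.
$$

\begin{thm}[{\cite{Sun}, \cite{LLS}, \cite[Theorem 1.6]{JLS}}]\label{thm:arch}
There are numbers $\Omega^\varepsilon\in\C^\times$, indexed by the characters $\varepsilon$ of $\pi_0(k_\infty^\times)$, such that for all balanced $\chi$ of type $j$,
$$
Z(\tfrac12,\chi_\infty,W_j)=\chi_\infty(\xi)\,\sqrt{-1}^{\,d\sum j_\iota}\,
\frac{L(\frac12,\Pi_\infty\otimes\chi_\infty)}{\Omega^{\sgn\chi}}.
$$
\end{thm}

In \cite{JLS} the branching vector is normalized at $z'$, and the dependence on $j$ is $(\xi_0\sqrt{-1}^{\,d})^{\sum j_\iota}$. Passing to $z$ replaces $\xi_0$ by $\xi$, and $\xi^{\sum j_\iota}=\chi_\infty(\xi)\sgn\chi(\xi)$. This gives the form above.

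These are the periods in \eqref{eq:lalg}. If the eigencomponents of $\omega$ are scaled to respect $\overline\Q$-structures, then $L^{\rm alg}(\chi)$ is algebraic \cite{Rag,LLS}. The proofs below work for any scaling.

\section{The Main Theorem}\label{sec:main}

Let $m=(m_\p)$ with all $m_\p\ge1$. A function on $\OO_p^\times$ is \emph{analytic of level $m$} if on each disc $y+\prod\p^{m_\p}$ it is a power series in the variables $\iota((x-y)/\varpi_\p^{m_\p})$, $\iota\in\Sigma_\p$, with coefficients tending to $0$. Its Gauss norm is the largest absolute value of a coefficient. A function $\phi$ on $C(p^\infty)$ is analytic of level $m$ if all the functions $x\mapsto\phi(x_0x)$ on $\OO_p^\times$ are, and $\|\phi\|_m$ is the maximum of their Gauss norms. A locally analytic distribution $\mu$ has \emph{growth} $h=(h_\p)$ if
$$
|\mu(\phi)|_p\le C\,p^{h\cdot m}\|\phi\|_m,\qquad h\cdot m=\sum_\p h_\p m_\p,
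$$
with $C$ independent of $m$ and $\phi$. Growth $0$ means that $\mu$ is a measure.

A \emph{multiplier} at $\p$ is a function $\CE$ on the quasi-characters of $k_\p^\times$, together with a $d$-dimensional Weil-Deligne representation $D$, such that
\begin{itemize}
\item[(i)] $\CE(\chi|\cdot|^s)\in\C[q^{\pm s}]$ for every $\chi$;
\item[(ii)] $\CE(\chi)=\varepsilon(\frac12,D\otimes\chi,\psi)^{-1}$ if the conductor of $\chi$ is large enough.
\end{itemize}
We attach to it the number
\begin{equation}\label{eq:alpha}
\alpha=\lambda(t)\,\delta(t)^{-1/2}\det(\Fr\mid D).
\end{equation}
By \eqref{eq:slope} and \eqref{eq:hodge}, $\ord\alpha=h(D)$.

If $D\subseteq\rho(\pi_\p)\otimes\rho(\sigma_\p)$, then $L(s,D\otimes\chi)/L(s,\Pi_\p\otimes\chi)$ is a polynomial in $q^{-s}$. Hence
$$
\CE_D(\chi)=\bigl(\gamma(s,D\otimes\chi,\psi)L(s,\Pi_\p\otimes\chi)\bigr)^{-1}\big|_{s=1/2}
$$
is a multiplier. It depends only on the semisimplification of $D$.

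For a smooth character $\nu=(\nu_1,\dots,\nu_{n+1};\nu'_1,\dots,\nu'_n)$ of $T(k_\p)$, let $I(\nu)$ be its normalized induction from $\overline B(k_\p)$. Put
$$
D_\nu=\bigoplus_{i+l\le n+1}\nu_i\nu'_l,\qquad\text{so that }\det D_\nu(x)=\nu(t(x)).
$$
We call $\nu$ a \emph{refinement} if $\Pi_\p$ is a quotient of $I(\nu)$. We consider two conditions on a multiplier:
\begin{itemize}
\item[(R)] $D$ has semisimplification $D_\nu$ for a refinement $\nu$, and $\CE=\CE_{D}$;
\item[(S)] $h(D)\ge r_\p$.
\end{itemize}
Condition (S) does not relate $D$ to $\Pi_\p$.

\begin{thm}\label{thm:main}
For each $\p\mid p$ let $(\CE_\p,D_\p)$ be a multiplier satisfying {\rm(R)} or {\rm(S)}. Then there is an $E$-valued locally analytic distribution $\mu$ on $C(p^\infty)$, of growth $(h(D_\p))_{\p\mid p}$, such that for all balanced $\chi$,
$$
\int_{C(p^\infty)}\widehat\chi\,d\mu=\prod_{\p\mid p}\CE_\p(\chi_\p)\cdot L^{\rm alg}(\chi).
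$$
\end{thm}

\begin{thm}\label{thm:dichotomy}
Let $D\subseteq\rho(\pi_\p)\otimes\rho(\sigma_\p)$ be a subrepresentation of dimension $d$. Then $h(D)\ge0$, and $(\CE_D,D)$ satisfies {\rm(R)} or {\rm(S)}.
\end{thm}

These are proved in sections \ref{sec:padicl} and \ref{sec:slope}. Together they give Theorem \ref{thm:A}.

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $D_\p=\eta_\p\oplus1^{\oplus(d-1)}$, where $\eta_\p$ is unramified and $\ord\eta_\p(\varpi_\p)=w(\p)+r_\p$. Let $\CE_\p(\chi)=\varepsilon(\frac12,D_\p\otimes\chi,\psi_\p)^{-1}$ for all $\chi$. Then (S) holds. On characters of conductor $\p^c$,
$$
\CE_\p(\chi)=\eta_\p(\varpi_\p)^{-c}\,\varepsilon(\tfrac12,\chi,\psi_\p)^{-d}
$$
up to a constant independent of $c$ and $\chi$. Apply the growth estimate of Theorem \ref{thm:main} to $\phi=\sum b_\chi\widehat\chi$ at the level $(c_\p+1)$. On each disc of that level, $x^{j^+}\phi(x_0x)$ is a polynomial of bounded degree. So its Gauss norm is at most a fixed multiple of its supremum.
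\end{proof}

We add two remarks. Fix a balanced $\chi$ and push $\widehat\chi\mu$ forward to $\Z_p^\times$ along the cyclotomic character. The result has order $\sum e_\p h(D_\p)$. By \cite{AV,Vis}, the interpolation formula determines it if this order is less than the number of critical points of $L(s,\Pi\otimes\chi)$. For $k=\Q$ and $h(D_p)\ge r_p$ uniqueness fails, as one can add a product of $r_p$ shifted logarithms.

Suppose next that all $h(D_\p)=0$ in Theorem \ref{thm:A} and that there are at least two critical points. Non-central critical values do not vanish, so this push-forward is a non-zero measure, as in \cite{Jan24}. By Weierstrass preparation its values have bounded valuation along a sequence of characters of growing conductor. Hence no exponent $w(\p)$ in Theorem \ref{thm:B} can be increased in that case.

\section{Topological formalism}\label{sec:top}

\subsection{Cochains}

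Fix a level $a=(a_\p)$. Give the finite adelic points the discrete topology and put
$$
\mathscr Y_G=G(k)\backslash G(\A_k)/K_\infty K^{(p)},\qquad
\mathscr Y_H=H(k)\backslash H(\A_k)/(H\cap K_\infty K^{(p)}).
$$
The group $G(k_p)$ acts on $\mathscr Y_G$ from the right. The two spaces are coverings, with groups $J$ and $K_0$, of the manifolds
$$
\mathscr X_G=\mathscr Y_G/J,\qquad \mathscr X_H=\mathscr Y_H/K_0 .
$$
By Borel-Serre, each is homeomorphic to the interior of a compact manifold with boundary. The manifold $\mathscr X_H$ has dimension $q_0$, and it is oriented by the generator fixed in section \ref{sec:modules}. The natural map $\mathscr X_H\to\mathscr X_G$ is proper, as are its analogues at other levels.

For a $J$-module $Q$, let $C_c^\bullet(\mathscr X_G,Q)$ be the complex of $Q$-valued singular cochains $\Phi$ on $\mathscr Y_G$ which satisfy $\Phi(\Delta g)=g^{-1}\Phi(\Delta)$ for $g\in J$, and which vanish on the simplices $\Delta$ lying over the complement of some compact subset of $\mathscr X_G$. It computes $H_c^\bullet(\mathscr X_G,Q)$, and its terms are exact functors of $Q$. The same notation applies to $\mathscr X_H$ and $K_0$-modules.

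Give $V=V(E)$ the supremum norm on $N_0$. This equals the supremum norm on $J$, so it is $J$-invariant. Let
$$
\mathcal C\subseteq C_c^\bullet(\mathscr X_G,V^\vee)
$$
be the subcomplex of bounded cochains. It arises from the complex with coefficients in the unit ball of $V^\vee$ by inverting $p$. So its cohomology is $H_c^\bullet(\mathscr X_G,V^\vee)$.

\subsection{Hecke operators}

Let $t'\in T(k_p)$ satisfy $t'N_0t'^{-1}\subseteq N_0$. Define a chain map by
$$
\langle U_{t'}\Phi(\Delta),P\rangle=\lambda(t')\sum_{u\in N_0/t'N_0t'^{-1}}\langle\Phi(\Delta ut'),(ut')^{-1}P\rangle .
$$
Since $\lambda(t')(t'^{-1}P)(x)=P(t'xt'^{-1})$, this operator has norm at most $1$ on $\mathcal C$. We write $U_\p=U_{t_\p}$. The $U_\p$ for different $\p$ commute on cochains.

For $v\in\Pi_p^J$, view $\omega\otimes v\otimes v^{(p)}$ as a cocycle with values in cusp forms. It defines a closed, rapidly decreasing $V^\vee$-valued form
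$$
\omega_v(g)=g_\infty\cdot(\omega\otimes v\otimes v^{(p)})(g),
$$
which is left $G(k)$-equivariant. A form with this equivariance gives a cochain as above: multiply by $g_p^{-1}$ and integrate over smooth simplices. Under this rule $U_{t'}$ corresponds to
$$
U_{t'}v=\lambda(t')\sum_uut'v .
$$
The inclusion of compactly supported forms into rapidly decreasing forms is a quasi-isomorphism, and cuspidal cohomology injects \cite[\S5]{Bo}. We obtain an injective, Hecke equivariant map $v\mapsto[\omega_v]$ into $H_c^{q_0}(\mathscr X_G,V^\vee)\otimes_E\overline\Q_p$. Consequently
\begin{equation}\label{eq:integral}
\text{the eigenvalues of $U_{t'}$ on $\Pi_p^J$ are $p$-adic integers.}
\end{equation}

\subsection{Koszul complexes}

Let $S$ be a set of primes above $p$. For a complex $Q$ with commuting endomorphisms $\partial_\p$, $\p\in S$, let $\Kos(Q)$ be the total complex of the Koszul complex $Q\to\bigoplus_{\p\in S}Q\to\cdots$. This construction preserves equivariant quasi-isomorphisms, and there is a natural projection $\Kos(Q)\to Q$.

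\begin{lem}\label{lem:koszul}
Suppose that $U_\p v=\alpha_\p v$ with $\alpha_\p\ne0$ for $\p\in S$. Let $\partial_\p=\alpha_\p^{-1}U_\p-1$ act on $\mathcal C$. Then, for $E$ large enough, $[\omega_v]$ lifts to $H^{q_0}(\Kos(\mathcal C))$.
\end{lem}

\begin{proof}
The complex $\mathcal C\otimes_E\overline\Q_p$ and the complex of compactly supported forms both map quasi-isomorphically to the complex of compactly supported cochains on smooth simplices. The second also maps quasi-isomorphically to the complex of rapidly decreasing forms. These three maps commute with the $U_\p$. For rapidly decreasing forms, $(\omega_v,0,\dots,0)$ is a Koszul cocycle.
\end{proof}

\section{Cohomological construction of the distribution}\label{sec:dist}

\subsection{Test functions at one prime}

Fix $\p$, a level $a$ and a real number $h$. Let $\CA_m$ be the Banach space of analytic functions of level $a+m$ on $\OO_\p^\times$. Let $\CL_m\subseteq\CA_m$ be the subspace of functions which on each disc of this level are linear combinations of the monomials $\prod_{\iota\in\Sigma_\p}\iota(x)^{-j_\iota}$, $j\in\CJ$.

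Choose nested sets $R_0\subseteq R_1\subseteq\cdots$ of representatives for $\OO_\p^\times/(1+\p^{a+m})$. The functions
$$
\bb_{m,y,i}(x)=x^{-j^+}\,\mathbf 1_{y+\p^{a+m}}(x)\Bigl(\frac{x-y}{\varpi^{a+m}}\Bigr)^i,\qquad y\in R_m,\quad i\in\Z_{\ge0}^{\Sigma_\p},
$$
form an orthonormal basis of $\CA_m$. Those with $i_\iota<r_\iota$ for all $\iota$ span $\CL_m$. By rescaling, the Gauss norm and the supremum norm on $\CL_m$ are equivalent uniformly in $m$. We write $|i|=\sum i_\iota$.

Let $Q$ be one of the direct systems $\CL$, $\CA$, $\CA/\CL$, and let $\mathcal Z$ be an $E$-Banach space. Let $\CB(Q,\mathcal Z)$ be the Banach space of sequences of continuous linear maps $\beta_m:Q_m\to\mathcal Z$ with $\sup_mp^{-hm}\|\beta_m\|<\infty$. Put
$$
(\partial\beta)_m=\beta_{m+1}|_{Q_m}-\beta_m .
$$
The kernel of $\partial$ on $\CB(\CA,\mathcal Z)$ consists of the distributions of growth $h$.

\begin{lem}\label{lem:extend}
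The operator $\partial$ is surjective on $\CB(Q,\mathcal Z)$. Every element of $\CB(\CL,\mathcal Z)^{\partial=0}$ extends to an element of $\CB(\CA,\mathcal Z)^{\partial=0}$.
\end{lem}

For $k_\p=\Q_p$ the second statement belongs to the classical theory, cf.\ \cite{Vis,Col}.

\begin{proof}
Each $Q_m$ has an orthonormal basis consisting of some of the $\bb_{m,y,i}$. Let $Q_m^{\rm low}$ be the span of those with $|i|\le eh$. By the binomial theorem, $\bb_{m,y,i}$ is a combination of the $\bb_{m+1,y',i'}$ with $y'\equiv y$ modulo $\p^{a+m}$ and $i'\le i$, with coefficients of valuation at least $|i'|/e$. The only term with $y'=y$ is $\varpi^i\bb_{m+1,y,i}$. This has two consequences.
\begin{itemize}
\item[(a)] The transition map sends $Q_m^{\rm low}$ to $Q^{\rm low}_{m+1}$. It has a left inverse $\ell_m$ there, of norm at most $p^h$: send $\bb_{m+1,y,i}$ to $\varpi^{-i}\bb_{m,y,i}$ if $y\in R_m$, and to $0$ otherwise.
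\item[(b)] The induced map $Q_m/Q_m^{\rm low}\to Q_{m+1}/Q_{m+1}^{\rm low}$ has norm at most $p^{-h'}$, where $h'=(\lfloor eh\rfloor+1)/e>h$.
\end{itemize}
Let $\beta\in\CB(Q,\mathcal Z)$. Define $\beta'_0=0$ and $\beta'_{m+1}=(\beta'_m+\beta_m)\circ\ell_m$ on $Q^{\rm low}_{m+1}$, and let $\beta'_{m+1}$ vanish on the other basis vectors. By (a) and the ultrametric inequality, $\beta'\in\CB(Q,\mathcal Z)$. The sequence $\epsilon=\beta-\partial\beta'$ vanishes on the spaces $Q_m^{\rm low}$. By (b), the series $\beta''_m=-\sum_{l\ge m}\epsilon_l|_{Q_m}$ converge and define an element of $\CB(Q,\mathcal Z)$. Then $\partial(\beta'+\beta'')=\beta$.

The orthonormal bases show that
$$
0\to\CB(\CA/\CL,\mathcal Z)\to\CB(\CA,\mathcal Z)\to\CB(\CL,\mathcal Z)\to0
$$
is exact. The snake lemma for $\partial$ gives the second statement.
\end{proof}

The union of the $\CL_m$ is the tensor product of the space of locally constant functions with the span of the monomials $x^{-j}$. For $c\ge0$, let $\pr_c$ be the projection of the first factor onto the span of the characters of conductor exactly $\p^c$.

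\begin{lem}\label{lem:projector}
The map $\pr_c:\CL_m\to\CL_c$ is defined over $E$ and vanishes for $c>a+m$. Its norm is at most $Cp^{r_\p(m-c)}$, with $C$ independent of $m$ and $c$.
\end{lem}

\begin{proof}
Let $\mathrm{Av}_c$ average the locally constant factor over $1+\p^c$, or over $\OO_\p^\times$ if $c=0$. Then $\pr_c=\mathrm{Av}_c-\mathrm{Av}_{c-1}$, with $\mathrm{Av}_{-1}=0$. Let $c\le a+m$. The operator $\mathrm{Av}_c$ replaces the characteristic function in $\bb_{m,y,i}$ by that of $(y+\p^c)\cap\OO_\p^\times$, divided by an index whose $p$-part divides $q^{a+m-c}$. The supremum of the result is at most $p$ raised to the power
$$
(a+m-c)\Bigl(\ord q+\frac{|i|}e\Bigr)\le\frac{a+m-c}{e}\sum_{\iota\in\Sigma_\p}\bigl(1+(r_\iota-1)\bigr)=(a+m-c)\,r_\p .\qedhere
$$
\end{proof}

\subsection{Several primes}

Now let $\alpha=(\alpha_\p)_{\p\mid p}$ be a tuple in $E^\times$, and put $h_\p=\ord\alpha_\p$. For a tuple $m$ put $\CL_m=\bigotimes_\p\CL_{\p,m_\p}$, a space of functions on $\OO_p^\times$. The group $K_0$ acts on it isometrically by $(y\phi)(x)=\phi(x/\det y)$. Let
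$$
\CB=\Bigl\{(\beta_m)\in\prod_m\CL_m^\vee\ \Big|\ \sup_mp^{-h\cdot m}\|\beta_m\|<\infty\Bigr\}.
$$
It carries commuting $K_0$-equivariant operators $\partial_\p$, one for each direction. Let $\CB^S$ be the common kernel of the $\partial_\p$ with $\p\in S$.

For each $\p$, the common kernel of any set of the other operators has the form $\CB(\CL_\p,\mathcal Z)$ for a Banach space $\mathcal Z$. By Lemma \ref{lem:extend}, $\partial_\p$ is surjective on it. By induction on $\#S$,
\begin{equation}\label{eq:resolution}
\CB^S\to\Kos(\CB)\quad\text{is a quasi-isomorphism of complexes of $K_0$-modules.}
\end{equation}
In the same way we may apply the second part of Lemma \ref{lem:extend} to one prime after another. Thus \emph{an element of $\CB$ killed by all $\partial_\p$, $\p\mid p$, extends to a distribution of growth $h$ on $\OO_p^\times$.}

\subsection{The modular symbol on cochains}

Let $V_m$ be the space of functions $F$ on $J$ which agree on each coset $J_mg^{-1}$ with an element $F^{[g]}\in V$. It carries the supremum norm, and $J$ acts by right translation. For $\Phi\in\mathcal C$ define
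$$
\Phi_m(\Delta)(F)=\lambda(t^m)\sum_{g\in J/J_m}\bigl\langle\Phi(\Delta gt^m),(gt^m)^{-1}F^{[g]}\bigr\rangle .
$$
The summands do not depend on the representatives, because $t^{-m}J_mt^m\subseteq J$. We get a chain map $\mathcal C\to C_c^\bullet(\mathscr X_G,V_m^\vee)$. If $1_\p$ denotes the standard basis vector, then
\begin{equation}\label{eq:Phim}
\|\Phi_m\|\le\|\Phi\|,\qquad \Phi_{m+1_\p}|_{V_m}=(U_\p\Phi)_m .
\end{equation}
For the inequality, note that $\lambda(t^m)(gt^m)^{-1}F^{[g]}$ takes the value $F(t^mxt^{-m}g^{-1})$ at $x\in N_0$. For the identity, represent $J/J_{m+1_\p}$ by the products $g\cdot t^mut^{-m}$ with $g\in J/J_m$ and $u\in N_0/N_{1_\p}$.

For $\phi\in\CL_m$, use \eqref{eq:factor} to define a function on $J$ by
$$
F_\phi(bzyz^{-1})=\lambda(b)\,\phi(\det y^{-1}),\qquad b\in\overline B\cap J,\quad y\in K_0 .
$$
If $\phi(x)=x^{-j}$, then $F_\phi=zP_j$. Together with \eqref{eq:Km} this shows that $F_\phi\in V_m$ for all $\phi\in\CL_m$. Moreover $\sup|F_\phi|_p\le\sup|\phi|_p$ and $F_{y\phi}=zyz^{-1}F_\phi$. For a simplex $\Delta$ of $\mathscr Y_H$ put
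$$
\Psi_m(\Phi)(\Delta)(\phi)=\alpha^{-m}\,\Phi_m(\Delta z^{-1})(F_\phi),
$$
where $z$ is placed in $G(k_p)$. Then $\Psi_m(\Phi)\in C_c^\bullet(\mathscr X_H,\CL_m^\vee)$.

The supports of these cochains grow with $m$. We therefore introduce the complex
$$
\mathcal C'=\Bigl(\prod_mC_c^\bullet(\mathscr X_H,\CB_m^\circ)\Bigr)[1/p],
$$
where $\CB_m^\circ$ is the ball of radius $p^{h\cdot m}$ in $\CL_m^\vee$. The operators $\partial_\p$ act on $\mathcal C'$. By \eqref{eq:Phim}, $\Psi=(\Psi_m)$ is a chain map $\mathcal C\to\mathcal C'$ which intertwines $\alpha_\p^{-1}U_\p-1$ with $\partial_\p$.

\subsection{Evaluation at characters}

For $v\in\Pi_\p$ put
\begin{equation}\label{eq:zm}
\zeta_m(\chi,v)=\Bigl(\frac{\lambda(t)}{\delta(t)\,\alpha}\Bigr)^m\,
\frac{Z(s,\chi,z^{-1}t^mv)}{L(s,\Pi_\p\otimes\chi)}\bigg|_{s=1/2}.
\end{equation}
This quantity does not involve the level $a$.

\begin{prp}\label{prp:global}
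Let $v=\otimes v_\p\in\Pi_p^J$, and suppose that $U_\p v=\alpha_\p v$ for $\p\in S$. Then there are finitely many pairs $(x_\Delta,\beta_\Delta)\in C(p^\infty)\times\CB^S$ such that
$$
\sum_\Delta\widehat\chi(x_\Delta)\,\beta_{\Delta,m}\bigl(\widehat\chi|_{\OO_p^\times}\bigr)=\chi_\infty(\xi)\prod_{\p\mid p}\zeta_{m_\p}(\chi_\p,v_\p)\cdot L^{\rm alg}(\chi)
$$
for all $m$ and all balanced $\chi$ of conductor dividing $\prod\p^{a_\p+m_\p}$.
\end{prp}

\begin{proof}
Let $\CB^\circ=\prod_m\CB_m^\circ$ be the unit ball of $\CB$. The functor $H_c^\bullet(\mathscr X_H,-)$ is the cohomology of a compact manifold relative to its boundary, so it commutes with products. Hence the inclusion
$$
C_c^\bullet(\mathscr X_H,\CB^\circ)[1/p]\subseteq\mathcal C'
$$
is a quasi-isomorphism. It commutes with the $\partial_\p$. Apply $\Psi$ to the lift in Lemma \ref{lem:koszul} and transport the result to this subcomplex. We obtain a class in $H^{q_0}$ of $\Kos(C_c^\bullet(\mathscr X_H,\CB))$. By \eqref{eq:resolution} and exactness in the coefficients, this group equals $H_c^{q_0}(\mathscr X_H,\CB^S)$. So there is a cocycle
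$$
\beta\in C_c^{q_0}(\mathscr X_H,\CB^S)
$$
whose $m$-th component represents $\Psi_m[\omega_v]$, for every $m$.

Choose a locally finite smooth triangulation of $\mathscr X_H$, and lift each oriented top simplex to a simplex $\Delta$ of $\mathscr Y_H$. Only finitely many of the $\beta_\Delta=\beta(\Delta)$ are non-zero. The determinant $\mathscr Y_H\to C(p^\infty)$ is locally constant; let $x_\Delta$ be its value on $\Delta$.

The functions $x\mapsto\widehat\chi(\det(g)x)$, $g\in\mathscr Y_H$, form a global section of the local system $\CL_m\otimes\overline\Q_p$. The sum in the proposition is the pairing of $\Psi_m[\omega_v]$ with this section and the fundamental class. It can be computed with a compactly supported form representing $[\omega_v]$. By Stokes' theorem and rapid decay, it can then be computed with $\omega_v$ itself.

On $\OO_p^\times$ we have $\widehat\chi(x)=\chi_p(x)x^{-j}$. Therefore
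$$
F_{\widehat\chi}^{[zyz^{-1}]}=\chi_p(\det y)\,zP_j\qquad(y\in K_0).
$$
Insert this in the definition of $\Psi_m$. For $g\in H(\A_k)$, the factors $g_p^{-1}$ and $g_\infty$ of section \ref{sec:top} act on the pairing with $P_j$ by $\det(g_p)^j$ and $\det(g_\infty)^{-j}$. They turn $\widehat\chi(\det g)$ into $\chi(\det g)$. Let $\varphi$ be the cusp form with Whittaker function $W_j\otimes v\otimes v^{(p)}$. Our sum becomes
$$
C_0\,\alpha^{-m}\lambda(t^m)\sum_{y\in K_0/K_m}\int_{H(k)\backslash H(\A_k)}\varphi(gyz^{-1}t^m)\,\chi(\det gy)\,dg,
$$
with a volume constant $C_0\ne0$ independent of $m$ and $\chi$. There are $\delta(t^m)^{-1}$ terms, and they are equal. The integral is the product of the local zeta integrals. The choice of $v^{(p)}$ and Theorem \ref{thm:arch} give the formula, after dividing $\beta$ by $C_0$.
\end{proof}

\section{$p$-adic $L$-functions for Rankin-Selberg convolutions}\label{sec:padicl}

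\subsection{Principal series}

We work at one prime $\p$. Let $\nu$ be any smooth character of $T(k_\p)$, and let $W_f$ be the Jacquet integral of $f\in I(\nu)$. We use the following result.

\begin{thm}[{\cite[Theorem 1.6(b)]{LLSS}}]\label{thm:llss}
There is a constant $C_\nu\ne0$ such that, for all $\chi$ and all $f\in I(\nu)$ supported in $\overline BzH$,
$$
Z(s,\chi,W_f)=\frac{C_\nu\,\chi(\xi)}{\gamma(s,D_\nu\otimes\chi,\psi)}\int_{H(k_\p)}f(zg)\chi(\det g)|\det g|^{s-\frac12}dg .
$$
\end{thm}

In \cite{LLSS} this is stated with $(z',\xi_0)$ in place of $(z,\xi)$, for $s$ in a strip which is non-empty when $\nu$ is nearly unitary. Our integrand has compact support. Vary $\nu$ by unramified twists, keeping $f(z\,\cdot)|_H$ fixed. Both sides are rational functions of $q^{-s}$ and the twist, and the zeta integral converges locally uniformly in the twist for $\mathrm{Re}\,s$ large \cite[\S3]{CPS}. So the identity holds for all $\nu$.

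Choose $a$ with $\nu$ trivial on $T(\p^a)$. Let $f_\nu\in I(\nu)$ be supported on $\overline BJ$ and equal to a non-zero constant on $J$. Then $t^mf_\nu$ is supported on $\overline BJ_m$, and on $J_m$ it equals $(\nu\delta^{-1/2})(t)^mf_\nu(1)$. Summing over $N_0/N_1$ gives
\begin{equation}\label{eq:eigen}
U_\p f_\nu=\alpha f_\nu,\qquad \alpha=\lambda(t)\delta(t)^{-1/2}\nu(t).
\end{equation}
This is the number \eqref{eq:alpha} for $D_\nu$.

Apply Theorem \ref{thm:llss} to $z^{-1}t^mf_\nu$. By \eqref{eq:Km} the integral runs over $K_m$, whose volume is $\delta(t)^m$ times that of $K_0$. After scaling $f_\nu$ we find
\begin{equation}\label{eq:ps}
\Bigl(\frac{\lambda(t)}{\delta(t)\,\alpha}\Bigr)^mZ(s,\chi,z^{-1}t^mW_{f_\nu})=\frac{\chi(\xi)}{\gamma(s,D_\nu\otimes\chi,\psi)}
\end{equation}
for all $m\ge0$ and all $\chi$ trivial on $1+\p^{a+m}$.

\subsection{A local Birch lemma}

Let $\mathfrak d$ be the largest fractional ideal of $k_\p$ on which $\psi$ is trivial, and $\mathfrak d^\times$ the set of its generators.

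\begin{lem}\label{lem:birch}
Let $W$ be a function on $G(k_\p)$ with $W(ug\kappa)=\psi(u)W(g)$ for $u\in N(k_\p)$ and $\kappa\in G(\p^a)$. Assume that $W(t(x))=0$ for all $x\in\mathfrak d^\times$. If $\chi$ has conductor $\p^c$ with $c\ge2a$, then $Z(s,\chi,z^{-1}t^cW)=0$ wherever the integral converges absolutely.
\end{lem}

\begin{proof}
Put $c^+=\lceil c/2\rceil$ and $c^-=\lfloor c/2\rfloor\ge a$. It suffices to show that
$$
W'(g)=\int_{H(\p^{c^+})}W(gyz^{-1}t^c)\chi(\det y)\,dy
$$
vanishes for $g\in H(k_\p)$.

Choose $x_0\in\mathfrak d^\times$ with $\chi(1+x)^{-1}=\psi(x_0\varpi^{-c}x)$ for $x\in\p^{c^+}$. Then
$$
\theta(1+Y)=\psi\bigl(x_0\varpi^{-c}\tau(Y)\bigr)
$$
is a character of $G(\p^{c^+})$. By Lemma \ref{lem:z} it equals $\chi^{-1}\circ\det$ on $H(\p^{c^+})$ and is trivial on $z^{-1}\overline B(\p^{c^+})z$. The function $g\mapsto W(gz^{-1}t^c)$ is right invariant under the latter group. By \eqref{eq:factor}, $W'$ is a multiple of its average against $\theta^{-1}$ over all of $G(\p^{c^+})$. Hence
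\begin{equation}\label{eq:howe}
W'(ug\kappa)=\psi(u)\theta(\kappa)W'(g),\qquad u\in N(k_\p),\quad\kappa\in G(\p^{c^+}).
\end{equation}

Suppose that $W'(g)\ne0$ with $g\in H(k_\p)$. Write $g=b\kappa$ with $\kappa\in H(\OO_\p)$ and $b$ upper triangular, with diagonal entries $b_1,\dots,b_n$. Put $b_{n+1}=1$ and $\tau'=\kappa\tau_1\kappa^{-1}$. By \eqref{eq:howe}, $\psi(bub^{-1})=\theta(\kappa^{-1}u\kappa)$ for $u\in N(\p^{c^+})$. Taking $u$ in the first factor of $G$, we obtain
\begin{equation}\label{eq:hess}
\tau'_{l,i}\in\p^{c^-}\quad(l>i+1),\qquad
b_i/b_{i+1}\in x_0\varpi^{-c}(\tau'_{i+1,i}+\p^{c^-}).
\end{equation}

Let $\mathbf e^*=(0,\dots,0,1)$. Let $M$ be the matrix with rows $\mathbf e^*\tau_1^n,\dots,\mathbf e^*\tau_1,\mathbf e^*$, and let $M'$ be the analogous matrix for $\tau'$. By \eqref{eq:tau}, $M$ is upper unipotent. By \eqref{eq:hess}, $M'$ is upper triangular modulo $\p^{c^-}$. Since $\mathbf e^*\kappa=\mathbf e^*$, we have $M'=M\kappa^{-1}$. So $\kappa$ is upper triangular modulo $\p^{c^-}$.

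We may therefore choose the decomposition $g=b\kappa$ with $\kappa\in H(\p^{c^-})$. Then $\tau'_{i+1,i}\equiv1$ modulo $\p^{c^-}$, and \eqref{eq:hess} gives
$$
g\in N(k_\p)\,t(x_0\varpi^{-c})\,H(\p^{c^-}).
$$
Now $z$ lies in $N$ and normalizes $G(\p^{c^-})=N(\p^{c^-})\overline B(\p^{c^-})$. So for $y\in H(\p^{c^+})$,
$$
gyz^{-1}t^c\in N(k_\p)\,t(x_0\varpi^{-c})\,\overline B(\p^{c^-})\,t^c\subseteq N(k_\p)\,t(x_0)\,G(\p^a).
$$
The function $W$ vanishes on this set. Hence $W'(g)=0$, a contradiction.
\end{proof}

\begin{prp}\label{prp:local}
Let $(\CE,D)$ be a multiplier at $\p$, and use its number $\alpha$ in \eqref{eq:zm}.
\begin{itemize}
\item[(i)] If {\rm(R)} holds, there are a level $a$ and a vector $v\in\Pi_\p^J$ with $U_\p v=\alpha v$, such that $\zeta_m(\chi,v)=\chi(\xi)\CE(\chi)$ whenever $\chi$ is trivial on $1+\p^{a+m}$.
\item[(ii)] In every case there is an eventually constant sequence $(v_c)_{c\ge0}$ in $\Pi_\p$ such that $\zeta_c(\chi,v_c)=\chi(\xi)\CE(\chi)$ whenever $\chi$ has conductor exactly $\p^c$.
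\end{itemize}
\end{prp}

\begin{proof}
(i) The Whittaker functional on $I(\nu)$ is unique up to scalars, so it factors through the generic quotient $\Pi_\p$. Take $v=W_{f_\nu}$ and use \eqref{eq:eigen} and \eqref{eq:ps}.

(ii) Let $\nu_n=\det D$ and let the other components of $\nu$ be trivial. Then $\det D_\nu=\det D$, so the two have the same $\alpha$.

We first find $v\in\Pi_\p$ which agrees with $W_{f_\nu}$ on $t(\mathfrak d^\times)$. Take a Whittaker function of $\sigma_\p$ which is non-zero at a point of $t(\mathfrak d^\times)$. One of its eigencomponents under $t(\OO_\p^\times)$ then vanishes nowhere on this set. The Kirillov model of $\pi_\p$ contains all smooth $\psi$-equivariant functions on $\GL_n(k_\p)$ with compact support modulo the unipotent subgroup \cite{BZ76}. So the values of the first factor on $t(\mathfrak d^\times)$ can be any locally constant function. This gives $v$.

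Apply Lemma \ref{lem:birch} to $v-W_{f_\nu}$. For $c$ large and $\chi$ of conductor $\p^c$, it shows that \eqref{eq:ps} holds with $m=c$ and with $v$ in place of $W_{f_\nu}$. For $c$ large, all the $L$-factors involved equal $1$. Moreover the $\varepsilon$-factor of a sufficiently ramified twist depends only on the dimension and the determinant \cite[Lemme 4.16]{Del}. Hence $\gamma(\frac12,D_\nu\otimes\chi,\psi)^{-1}=\CE(\chi)$, and we take $v_c=v$.

Finitely many $c$ remain. For each character $\eta$ of $\OO_\p^\times$ of conductor $\p^c$, choose an extension $\chi_\eta$ to $k_\p^\times$. By \eqref{eq:jpss} there is $W_\eta\in\Pi_\p$ with
$$
Z(s,\chi_\eta,W_\eta)=\eta(\xi)\,\CE(\chi_\eta|\cdot|^{s-\frac12})\,L(s,\Pi_\p\otimes\chi_\eta).
$$
Average $W_\eta$ over $H(\OO_\p)$ against $\eta\circ\det$. This preserves the identity and kills the zeta integrals of all $\chi$ with $\chi|_{\OO_\p^\times}\ne\eta$. Now take
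$$
v_c=\bigl(\delta(t)\alpha/\lambda(t)\bigr)^c\,t^{-c}z\sum_\eta W_\eta .\qedhere
$$
\end{proof}

\subsection{The interpolation formula}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $S$ be the set of primes above $p$ where (R) holds, and $S'$ its complement. Define $\alpha_\p$ by \eqref{eq:alpha}, so that $h_\p=h(D_\p)$. For $\p\in S$ take $a_\p$ and $v_\p$ from Proposition \ref{prp:local}(i). For $\p\in S'$ take the sequence $(v_{\p,c})$ from part (ii), and choose $a_\p$ so that $G(\p^{a_\p})$ fixes all its members.

For $c=(c_\p)_{\p\in S'}$ put
$$
v^c=\bigotimes_{\p\in S}v_\p\otimes\bigotimes_{\p\in S'}v_{\p,c_\p}.
$$
Only finitely many distinct vectors occur. Apply Proposition \ref{prp:global} once to each. We get pairs $(x_\Delta,\beta^c_\Delta)$, all defined over one field $E$. By adding zero terms we may index them by a single finite set, with $x_\Delta$ independent of $c$. The $\beta^c_\Delta$ form a finite subset of $\CB^S$.

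Write $m_S$ for the part of a tuple $m$ indexed by $S$. For $\phi\in\CL_m$ define
$$
\mu_{\Delta,m}(\phi)=\sum_c\beta^c_{\Delta,(m_S,c)}(\pr_c\phi),\qquad \pr_c=\prod_{\p\in S'}\pr_{\p,c_\p}.
$$
Only the $c$ with $c_\p\le a_\p+m_\p$ contribute. These functionals are compatible as $m$ grows. In the directions of $S$ this holds because $\beta_\Delta^c\in\CB^S$. In the directions of $S'$ the formula does not involve $m_\p$.

By Lemma \ref{lem:projector}, the term indexed by $c$ has norm at most
$$
C\prod_{\p\in S}p^{h_\p m_\p}\prod_{\p\in S'}p^{h_\p c_\p+r_\p(m_\p-c_\p)}\le C'p^{h\cdot m}.
$$
The last inequality uses $c_\p\le a_\p+m_\p$ and condition (S). Thus $\mu_\Delta$ lies in $\CB$ and is killed by all $\partial_\p$. As noted after \eqref{eq:resolution}, it extends to a distribution of growth $h$ on $\OO_p^\times$. Then
$$
\mu(\phi)=\sum_\Delta\mu_\Delta\bigl(x\mapsto\phi(x_\Delta x)\bigr)
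$$
is a distribution of growth $h$ on $C(p^\infty)$.

Let $\chi$ be balanced, with conductor exponents $c$ on $S'$. Then $\pr_c$ fixes $\widehat\chi|_{\OO_p^\times}$, and the other projections kill it. Taking $m_S$ large, Propositions \ref{prp:global} and \ref{prp:local} give
$$
\mu(\widehat\chi)=\chi_\infty(\xi)\prod_{\p\mid p}\chi_\p(\xi)\CE_\p(\chi_\p)\cdot L^{\rm alg}(\chi).
$$
Finally $\chi_\infty(\xi)\prod_\p\chi_\p(\xi)=1$, because $\xi=\pm1$ and $\chi$ is unramified outside $p\infty$.
\end{proof}

\section{On the slope condition}\label{sec:slope}

It remains to prove Theorem \ref{thm:dichotomy}. We fix $\p$ and write $r=r_\p$. The \emph{Frobenius slopes} of a Weil-Deligne representation are the valuations of the eigenvalues of $\Fr$. On an irreducible representation they are all equal.

We recall a description of Jacquet modules \cite[\S9]{Ze}, \cite{BZ77}. A generic representation of a general linear group is induced from generalized Steinberg representations attached to segments $(\varrho|\cdot|^l,\dots,\varrho|\cdot|,\varrho)$ of supercuspidals. In this order the slopes increase along a segment. The initial parts of a segment correspond to the subrepresentations of its Weil-Deligne representation. Choose an initial part of each segment. By the geometric lemma, their union is the cuspidal support of the first factor in a constituent of the normalized Jacquet module along an upper triangular maximal parabolic. If all the $\varrho$ are characters, then every shuffle of the segments occurs in the Jacquet module along the upper triangular Borel subgroup.

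The next lemma is the familiar inequality between Newton and Hodge polygons, going back to Hida (cf.\ \cite{Hi,LS}).

\begin{lem}\label{lem:newton}
The sum of any $i$ Frobenius slopes of $\rho(\pi_\p)$ is at least $w_1+\dots+w_i$, with equality for $i=n+1$. The same holds for $\rho(\sigma_\p)$ and the $w'_l$, with equality for $l=n$.
\end{lem}

\begin{proof}
Order the slopes as $s_1\le\dots\le s_{n+1}$. The Hodge polygon is convex, so it suffices to treat $i=n+1$ and the $i$ with $s_i<s_{i+1}$. Let $t'=(\diag(\varpi1_i,1_{n+1-i}),1)$. The members of slope at most $s_i$ form an initial part of each segment. So $t'$ has an eigenvalue of valuation $s_1+\dots+s_i$ on the normalized Jacquet module of type $(i,n+1-i)$.

By Jacquet's lemma, $\Pi_\p^J$ surjects onto the vectors of this module fixed by the Levi part of $J$. The surjection carries $U_{t'}$ to $\lambda(t')\delta(t')^{-1/2}t'$. For $a$ large, \eqref{eq:integral} therefore gives
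$$
s_1+\dots+s_i\ge-\ord\bigl(\lambda(t')\delta(t')^{-1/2}\bigr)=w_1+\dots+w_i .
$$
For $i=n+1$ the element $t'$ is central, and \eqref{eq:integral} also applies to its inverse. The proof for $\sigma$ is the same.
\end{proof}

\begin{prp}\label{prp:staircase}
Let $D\subseteq\rho(\pi_\p)\otimes\rho(\sigma_\p)$ be a $\Fr$-stable subspace of dimension $d$. Then $h(D)\ge0$. If $h(D)<r$, there are bases $(u_i)$ of $\rho(\pi_\p)$ and $(u'_l)$ of $\rho(\sigma_\p)$ such that $D$ is spanned by the $u_i\otimes u'_l$ with $i+l\le n+1$.
\end{prp}

\begin{proof}
Write $h=h(D)$. Start with $\Fr$-eigenbases $(u_i)$ and $(u'_l)$, of slopes $s_i$ and $s'_l$. There is a set $I$ of $d$ pairs $(i,l)$ such that $D$ projects isomorphically onto the span of the $u_i\otimes u'_l$ with $(i,l)\in I$. Reorder the bases so that the numbers $n_i$ of elements of $I$ in row $i$, and $n'_l$ in column $l$, are non-increasing. Put
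$$
x_i=\sum_{m\le i}(s_m-w_m),\qquad x'_l=\sum_{m\le l}(s'_m-w'_m).
$$
By Lemma \ref{lem:newton} these numbers are non-negative, and $x_0=x_{n+1}=x'_0=x'_n=0$.

Let $I_0=\{(i,l)\mid i+l\le n+1\}$. The projection commutes with $\Fr$, so summation by parts gives
\begin{multline*}
h=\sum_{i=1}^n(n_i-n_{i+1})x_i+\sum_{l=1}^{n-1}(n'_l-n'_{l+1})x'_l\\
+\sum_{(i,l)\in I}(w_i+w'_l)-\sum_{(i,l)\in I_0}(w_i+w'_l).
\end{multline*}
By \eqref{eq:gap}, it follows that $h\ge r\cdot\#(I\setminus I_0)\ge0$.

Assume from now on that $h<r$. Then $I=I_0$, and
\begin{equation}\label{eq:hsum}
\sum_ix_i+\sum_lx'_l=h<r .
\end{equation}
The space $D$ is the graph of a $\Fr$-equivariant map $A$ from the span of the basis vectors in $I_0$ to the span of the others. Suppose that $A$ has a non-zero entry from $(i,l)\in I_0$ to $(i',l')\notin I_0$. Then $s_i+s'_l=s_{i'}+s'_{l'}$. So the difference $g=(w_{i'}+w'_{l'})-(w_i+w'_l)$ equals
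$$
(x_i-x_{i-1}-x_{i'}+x_{i'-1})+(x'_l-x'_{l-1}-x'_{l'}+x'_{l'-1}).
$$
The first bracket is at most $2x_i$ if $i'=i+1$, and at most $\sum_mx_m$ otherwise. The second is bounded in the same way.

In particular $g\le2h<2r$. By \eqref{eq:gap} and the inequalities $w_{m+1}-w_m\ge r$, this forces $i+l=n+1$ and $i'+l'=n+2$. On the other hand $g\ge r>h$, so $i'=i+1$ or $l'=l+1$. Two cases remain:
$$
(i',l')=(i+1,l)\ \text{ and }\ x_i\ge r/2,\qquad\text{or}\qquad(i',l')=(i,l+1)\ \text{ and }\ x'_l\ge r/2 .
$$
By \eqref{eq:hsum}, at most one of the numbers $x_i$, $x'_l$ is $\ge r/2$. So $A$ has at most one non-zero entry, say $c$. In the first case replace $u_i$ by $u_i+cu_{i+1}$. In the second replace $u'_l$ by $u'_l+cu'_{l+1}$. The new bases have the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dichotomy}]
We have $h(D)\ge0$ by Proposition \ref{prp:staircase}. Suppose that (S) fails, and take bases as in that proposition. The stabilizer of $D$ in $\GL_{n+1}(\C)\times\GL_n(\C)$ contains the Borel subgroup defined by these bases. It contains no negative simple root subgroup, so it equals this Borel subgroup. As $D$ is stable under the Weil group and under the exponential of the monodromy operator, both flags consist of Weil-Deligne subrepresentations.

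Let $\nu_1,\dots,\nu_{n+1}$ and $\nu'_1,\dots,\nu'_n$ be their successive quotients. Then $D$ has semisimplification $D_\nu$. Filter $\rho(\pi_\p)$ by partial sums of its indecomposable summands, and pass to the associated graded of the flag. Each step becomes a sum of subrepresentations of the summands, with unchanged semisimplification. Hence $(\nu_i)$ is a shuffle of the segments of $\pi_\p$. The same holds for $(\nu'_l)$ and $\sigma_\p$.

So $\nu$ occurs in the normalized Jacquet module of $\Pi_\p$ along $B$. This module is finite-dimensional and $T$ is abelian, so $\nu$ occurs as a subrepresentation. By second adjointness $\Pi_\p$ is a quotient of $I(\nu)$. Thus (R) holds.
\end{proof}

\end{document}
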